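\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ee}{\mathrm e}
\newcommand{\Lb}{\mathsf L}
\newcommand{\cA}{\mathcal A}
\newcommand{\head}[1]{\medskip\noindent{\bfseries #1}}

\title{Edwards-Anderson spin glasses aged at different temperatures have vanishing overlap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simulations show that rare regions of an aging spin glass are highly sensitive to temperature, and suggest that this off-equilibrium temperature chaos eventually covers the whole sample. Here we prove a bound that holds for typical regions. We consider the nearest-neighbor Edwards-Anderson model in any dimension $d\ge2$, with Gaussian couplings or with $\pm J$ couplings of which an arbitrarily small fraction is made Gaussian. Two replicas age for times at least $t$ at any two different temperatures. Their mean squared overlap in a ball of radius $r$ is then at most $[r^{-1}+(\log t)^{-1/(d-1)}]^{1-o(1)}$, whatever the size of the sample. Consequently, the local chaotic parameter tends to zero in typical regions with spin-glass order. The bound takes effect at a scale at most quasi-polynomial in $1/|T_1-T_2|$. It also holds along a single history: after a temperature shift the system loses its overlap with its former state, no matter how long that state had aged.
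\end{abstract}

\section*{Introduction}

Scaling theories predict that the order of a spin glass is rearranged at long distances by any change of temperature~\cite{mckay,fisher,bray}. This temperature chaos (TC) is often invoked to explain rejuvenation and related experiments~\cite{jonason,zhai,review}. The prediction, however, concerns Gibbs measures, and an experimental spin glass never reaches equilibrium.

The Janus Collaboration~\cite{janus21} gave TC an off-equilibrium meaning by comparing, inside a ball, replicas aged at two temperatures. In their simulation of the three-dimensional $\pm J$ Edwards-Anderson model most balls show little chaos. The most chaotic $1\%$ or $0.1\%$ of them show an effect that grows with the coherence length $\xi$. A fit for $\xi\le12.5$ extrapolates to complete chaos beyond a crossover length $\xi^*$. Later simulations connected this effect with rejuvenation~\cite{janus23}. Dynamic TC has also been studied on hierarchical lattices, by means of effective renormalized dynamics~\cite{sasaki,scheffler}.

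The mathematical results concern equilibrium. In mean-field theory, TC holds for generic even $p$-spin mixtures~\cite{panchenko} and for some spherical mixtures~\cite{bsz}, and fails for pure spherical models~\cite{subag}. Aronow and Lopatto~\cite{aronow} recently proved it for the Sherrington-Kirkpatrick model. Ganguly, Ginsburg and Himwich~\cite{ganguly} proved that the free energies of the continuum directed polymer decouple at widely separated low temperatures. For the Edwards-Anderson model, the closest results are Chatterjee's proof of chaos under a perturbation of the \emph{couplings}~\cite{chatterjee} and its extension by Chen, Kim and Sen~\cite{cks}. These proofs need the fresh randomness of the perturbation, which a change of temperature does not supply. Gauge symmetry also gives a conditional result, which derives TC from a reentrant phase boundary~\cite{nishimori}. We know of no published proof of TC for this model, in or out of equilibrium.

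Here we show that the overlap of two aging replicas vanishes at large scales, for every pair of distinct temperatures. The bound is on the average over all balls, so it covers typical regions and not only the rare ones measured in Ref.~\cite{janus21}. The proof bounds the overlap of any two states by their excess free energies, and then shows that the dynamics makes these small. It uses no assumption about the nature of the spin-glass phase.

\section*{Results and Discussion}

\head{Model.} Ising spins on the torus of side $L$ in dimension $d\ge2$ have energy $H=-\sum_{\langle x,y\rangle}J_{xy}\sigma_x\sigma_y$. The couplings are independent, with law
\begin{equation}\label{eq:law}
P(dx)=\tfrac{1-\bar\rho}{2}(\delta_{1}+\delta_{-1})+\rho(x)\,dx,\qquad
c_0\ee^{-x^2/c_0}\le\rho(x)\le c_0^{-1}\ee^{-c_0|x|},
\end{equation}
where $c_0>0$, $\rho$ is even and $\bar\rho=\int\rho\in(0,1]$. This includes the Gaussian model, and the $\pm J$ model with any positive fraction $\bar\rho$ of Gaussian bonds. Each spin is updated at rate one by the Metropolis or heat-bath rule.

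The temperatures $T_1\ne T_2$ lie in a fixed compact subinterval of $(0,\infty)$. We write $\beta_i=1/T_i$, denote the Gibbs measures by $\mu_i$, and set
\[
\Theta=\log\bigl(\ee+|T_1-T_2|^{-1}\bigr).
\]
The positive constants $c,C,C_0$ depend only on $d$, $P$ and the interval, and $c,C$ may change from line to line.

We treat two protocols. In both, $\tau$ is obtained by evolving a uniformly random configuration at $T_2$ for a time $t_{\mathrm w2}$. In the \emph{quench} protocol of Ref.~\cite{janus21}, $\sigma$ is an independent replica of the same sample, aged at $T_1$ for a time $t_{\mathrm w1}$. In the \emph{shift} protocol, $\sigma$ is obtained by evolving $\tau$ itself at $T_1$ for a further time $t_{\mathrm w1}$. Averages over thermal histories are written $\langle\cdot\rangle$, and averages over samples $\E$.

\head{The two-temperature overlap.} Let $B_r$ be a Euclidean ball of radius $r$, with $d\le r\le L/4$, containing $N_r$ sites. Define
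\[
q_{T_1,T_2}=\frac1{N_r}\sum_{x\in B_r}\sigma_x\tau_x,\qquad
\Psi(\eta)=\eta\,\exp\Bigl\{C\Theta\,[\log(\ee/\eta)]^{2/3}\Bigr\}.
\]
For fixed temperatures, $\Psi(\eta)=\eta^{1-o(1)}$ as $\eta\to0$.

\begin{theorem}\label{thm:main}
Let $t=\min(t_{\mathrm w1},t_{\mathrm w2})\ge\ee$ and $\max\{r^{-1},(\log t)^{-1/(d-1)}\}\le\eta\le1$. In both protocols,
\begin{equation}\label{eq:main}
\E\langle q_{T_1,T_2}^2\rangle\le\Psi(\eta).
\end{equation}
In the quench protocol, moreover, as $r\to\infty$ and uniformly in $L$,
\begin{equation}\label{eq:uniform}
\sup_{t_{\mathrm w1},t_{\mathrm w2}\ge0}\E\langle q_{T_1,T_2}^2\rangle\le(\log r)^{-1/(d-1)+o(1)} .
\end{equation}
\end{theorem}

The times are unrestricted, so the theorem covers those at which the two coherence lengths match, as required in Ref.~\cite{janus21}.

\head{The local chaotic parameter.} In the quench protocol, Ref.~\cite{janus21} studies the distribution function $F(x)=\Pp(X<x)$ of
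\[
X=\frac{\langle q_{T_1,T_2}^2\rangle}{\mathcal D},\qquad
\mathcal D=\sqrt{\langle q_{T_1,T_1}^2\rangle\langle q_{T_2,T_2}^2\rangle}\,,
\]
where $q_{T_i,T_i}$ is the overlap of two independent replicas aged at $T_i$ for time $t_{\mathrm wi}$. Markov's inequality and Eq.~\eqref{eq:main} give, for all $x>0$ and $0<\theta<1$,
\begin{equation}\label{eq:F}
1-F(x)\le\Pp(\mathcal D<\eta^{\theta})+\frac{\Psi(\eta)}{x\,\eta^{\theta}} .
\end{equation}
The last term tends to zero with $\eta$. Thus, outside an event of vanishing probability, every ball with $\mathcal D\ge\eta^\theta$ is completely chaotic. If typical balls have this much order, then $X\to0$ in probability. This is the strong-chaos limit extrapolated in Ref.~\cite{janus21}, now at every probability level $F<1$.

Some condition on $\mathcal D$ is necessary, since at high temperature all three squared overlaps are of order $1/N_r$. We do not prove that a spin-glass phase exists, but the condition is mild. For $r\le(\log t)^{1/(d-1)}$ it reads $\mathcal D\ge r^{-\theta}$. In three dimensions, simulations find that the equal-temperature overlap correlation decays inside the coherence length with an exponent near $0.4$~\cite{janus09}.

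\head{The crossover scale.} Fix $\theta<1$. The ratio $\Psi(\eta)/\eta^\theta$ is at most $\eta^{(1-\theta)/2}$ once $\log(1/\eta)\ge C_\theta\Theta^3$. Hence the bound takes effect when both $r$ and $(\log t)^{1/(d-1)}$ exceed
\begin{equation}\label{eq:cross}
\exp(C_\theta\Theta^3),\qquad\text{where }\Theta\sim\log\frac1{|T_1-T_2|}\ \text{ as }T_2\to T_1.
\end{equation}
This upper bound is compatible with the power law $\xi^*\propto|T_1-T_2|^{-1/\zeta_{\rm NE}}$, $\zeta_{\rm NE}=1.19(2)$, fitted in Ref.~\cite{janus21}. It does not determine that exponent.

\head{Temperature shifts.} In the shift protocol, $q_{T_1,T_2}$ is the autocorrelation between the instant of the shift and a time $t_{\mathrm w1}$ later. For $t_{\mathrm w2}\ge t_{\mathrm w1}$ the bound~\eqref{eq:main} does not involve $t_{\mathrm w2}$, and it holds even if $\tau$ is in equilibrium. Without a shift, the autocorrelation of a very old spin glass is expected to stay on a positive plateau. After any shift, heating or cooling, it decays to zero at a rate that further aging cannot slow down. This is rejuvenation at the level of configurations. We make no claim about the a.c.\ susceptibility.

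\head{The excess free energy.} The dynamics enters through one number. Let $\KL$ denote relative entropy, so that $T_i\,\KL(\nu|\mu_i)$ is the free energy of $\nu$ in excess of its equilibrium value.

\begin{theorem}\label{thm:entropy}
Let $\nu_J$ be any law of $(\sigma,\tau)$ given the couplings, such that the law of $(J,\sigma,\tau)$ is translation invariant. Put $h=L^{-d}\,\E\,\KL(\nu_J|\mu_1\otimes\mu_2)$. If $\max\{h,1/r\}\le\eta\le1$, then $\E\langle q_{T_1,T_2}^2\rangle\le\Psi(\eta)$.
\end{theorem}

The logarithm in Theorem~\ref{thm:main} comes from a worst-case estimate of $h$. Whenever $h$ is in fact $O(1/\xi)$, Theorem~\ref{thm:entropy} gives $\xi^{-1+o(1)}$ for balls of radius $r\sim\xi$. The case $h=0$ is equilibrium TC.

\head{The mechanism.} Summing out a spin with only two nonzero bonds leaves an effective coupling that depends on the temperature, as in the renormalization picture of chaos~\cite{mckay}. The two bonds can be varied so as to change the effective coupling at one temperature and not at the other. Such spins are rare, and correlations might simply avoid them. We show that they cannot, because the freedom spreads: a strong effective bond allows the couplings of the next site to be transferred elsewhere, which frees that site in turn. The spreading follows the rule of the East model~\cite{east,cdg}. In this way the signs of almost all couplings can be changed by moves that are each invisible at one of the two temperatures. Gauge symmetry then forces the two-temperature correlations to decay, as in Refs.~\cite{chatterjee,cks}. To make the moves exact, we first pass to an auxiliary model with almost the same free energy.

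\section*{Conclusions}

We have proved that Edwards-Anderson spin glasses aged at different temperatures have vanishing overlap in large regions, in every dimension $d\ge2$. Wherever there is spin-glass order, this turns the rare-event signal of Ref.~\cite{janus21} into complete chaos, and it forces rejuvenation of the configuration after any temperature shift.

Several questions remain. The pure $\pm J$ model simulated in Ref.~\cite{janus21} is not covered, because our constants diverge as $\bar\rho\to0$. The constants are also far too large for comparison with experiments, and our updates occur at random times and not in ordered sweeps. Finally, it would be valuable to replace Eq.~\eqref{eq:cross} by a power law.

\section*{Methods}

For a cube $\Lambda$ with free boundaries and $B\subset\Lambda$, let $\mu_\Lambda$ be the product of the two Gibbs measures on $\Lambda$, and set
\[
G_\Lambda(\lambda,B)=\log\mu_\Lambda\Bigl[\exp\Bigl(\lambda\sum_{x\in B}\sigma_x\tau_x\Bigr)\Bigr].
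\]
The theorems follow from two estimates. The first is proved in Supplementary Note 1, and the second in Notes 2--5.

\begin{proposition}\label{prop:relax}
Let $\nu_t$ be the law at time $t\ge\ee$ of the dynamics at temperature $T_i$. Then
\[
L^{-d}\,\E\sup_{\nu_0}\KL(\nu_t|\mu_i)\le C\max\{(\log t)^{-1/(d-1)},L^{-1}\}.
\]
\end{proposition}

\begin{proposition}\label{prop:static}
If $\Lambda$ has side $\ell$, $0\le\lambda\le1$, and $m\ge C_0\Theta$ is an integer, then
\[
\ell^{-d}\,\E\, G_\Lambda(\lambda,B)\le\chi\lambda^2+C\ee^{-cm^3}+C/\ell,\qquad \chi=\ee^{C\Theta m^2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Enclose $B_r$ in a cube $\Lambda$ of side $\ell=\lfloor2r\rfloor+1$. Pack at least $(L/2\ell)^d$ disjoint translates of $\Lambda$ in the torus, and remove the bonds that leave them. This changes $\log(\mu_1\otimes\mu_2)$ by at most $C\sum|J|$, summed over the removed bonds. Relative entropy with respect to a product measure is superadditive. By translation invariance, the marginal $\nu_\Lambda$ of $\nu_J$ therefore satisfies
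\[
\E\,\KL(\nu_\Lambda|\mu_\Lambda)\le C\ell^d(h+1/\ell)\le C\ell^d\eta .
\]

Let $Q=\ell^{-d}\sum_{B_r}\sigma_x\tau_x$, so that $|Q|\le1$ and $|q_{T_1,T_2}|\le C|Q|$. Let $I$ consist of $0$ and the numbers $2^{-k}$ with $0\le k\le\lceil\log_2(1/\eta)\rceil$. Put $\Phi=\max_{\lambda\in I}(\lambda|Q|-\chi\lambda^2)\ge0$. Either $|Q|/2\chi\le\eta$, or $I$ has a point between $|Q|/4\chi$ and $|Q|/2\chi$. In both cases $Q^2\le\chi(6\Phi+2\eta)$. The entropy inequality and the symmetry $\sigma\to-\sigma$ of $\mu_\Lambda$ give
\[
\ell^d\langle\Phi\rangle\le\KL(\nu_\Lambda|\mu_\Lambda)+\log(2|I|)+\max_{\lambda\in I}\bigl[G_\Lambda(\lambda,B_r)-\ell^d\chi\lambda^2\bigr].
\]
Since $G_\Lambda$ is $C$-Lipschitz in each coupling, its variance is at most $C\ell^d$ by the Efron-Stein inequality. The mean of the maximum thus exceeds the maximum of the means by at most $C|I|\ell^{d/2}$. Using Proposition~\ref{prop:static} and $\ell^{-d/2}\le\eta$, we obtain
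\[
\E\langle q_{T_1,T_2}^2\rangle\le C\chi\bigl[\eta\log(\ee/\eta)+\ee^{-cm^3}\bigr].
\]
Take $m=\lceil(c^{-1}\log(\ee/\eta))^{1/3}\rceil$. If $m\ge C_0\Theta$, this proves the theorem. Otherwise $\Psi(\eta)\ge1$, provided the constant in $\Psi$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the chain rule, $\KL(\nu_J|\mu_1\otimes\mu_2)$ is the relative entropy of the law of $\tau$ plus the mean relative entropy of the law of $\sigma$ given $\tau$. Proposition~\ref{prop:relax} bounds both terms in both protocols, so $h\le C\eta$. Apply Theorem~\ref{thm:entropy} with $C\eta$ in place of $\eta$; the claim is trivial if $C\eta>1$. This gives Eq.~\eqref{eq:main}, and also Eq.~\eqref{eq:uniform} for $t\ge\sqrt r$.

Suppose now that, say, $t_{\mathrm w1}\le\sqrt r$ in the quench protocol. Information reaches $x$ from graph distance $k$ only along a path of $k$ successive updates, which has probability at most $(2dt_{\mathrm w1})^k/k!$. Outside this event, $\sigma_x$ equals a function of the initial spins and updates within distance $k$, whose mean is zero by symmetry. Hence $|\langle\sigma_x\sigma_y\rangle|\le C\ee^{-c|x-y|}$ for $|x-y|\ge C\sqrt r$. By independence of the replicas, $\langle q_{T_1,T_2}^2\rangle\le N_r^{-2}\sum_{x,y\in B_r}|\langle\sigma_x\sigma_y\rangle|\le Cr^{-d/2}$.
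\end{proof}

\section*{Supplementary Note 1: Relaxation of the excess free energy}

We prove Proposition~\ref{prop:relax} by combining entropy production~\cite{holley} with canonical paths~\cite{jerrum,bkmp}. Write $\mu=\mu_i$, $\beta=\beta_i$ and $\phi_s=\nu_s/\mu$, and let $\mathcal E$ be the Dirichlet form. For a set $U$ of sites, every configuration on $U$ has $\mu$-probability at least $\ee^{-Y_U}$, where
\[
Y_U=\sum_{x\in U}\Bigl(\log2+2\beta\sum_{y\sim x}|J_{xy}|\Bigr).
\]
In particular $\KL(\nu_0|\mu)\le Y$, the value of $Y_U$ for the whole torus, and $\E Y\le CL^d$. Since $-\frac{d}{ds}\KL(\nu_s|\mu)\ge\mathcal E(\sqrt{\phi_s})$, some $s\le t$ has $\mathcal E(\sqrt{\phi_s})\le Y/t$. Also $\KL(\nu_t|\mu)\le\KL(\nu_s|\mu)$.

Given an integer $\ell\le L$, remove coordinate hyperplanes with spacings between $\ell$ and $2\ell$, and order the sites of each remaining box lexicographically. Let $W$ be the largest value of $\sum|J|$ over the bonds of the box joining an initial segment of this order to the rest. Call the box regular if $W\le C\ell^{d-1}$ and $Y_{\rm box}\le C\ell^d$. Each such cut has $O(\ell^{d-1})$ bonds and $P$ has exponential tails. So for large $C$ a box is irregular with probability at most $C\ell^d\ee^{-\ell^{d-1}}$. Let $U$ be the union of the hyperplanes and the irregular boxes. By the Cauchy-Schwarz inequality, $\E Y_U\le CL^d/\ell$.

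Given the spins in $U$, the regular boxes are independent. Consider one of them, with $n$ sites and conditional measure $\mu'$. Join $\sigma$ to $\sigma'$ by flipping the differing spins in order. Let $\omega$ agree with $\sigma'$ on an initial segment and with $\sigma$ elsewhere, and let $\bar\omega$ make the opposite choices. Then $\mu'(\sigma)\mu'(\sigma')\le\ee^{4\beta W}\mu'(\omega)\mu'(\bar\omega)$, and $(\omega,\bar\omega)$ and the segment determine $(\sigma,\sigma')$. The paths through a flip $\omega\to\omega^x$ thus have total weight at most $\ee^{4\beta W}\min\{\mu'(\omega),\mu'(\omega^x)\}$. For both update rules, the stationary flux of this flip is at least half of that minimum. Hence $\mathrm{Var}_{\mu'}g\le2n\ee^{4\beta W}\mathcal E_{\rm box}(g)$.

On a finite space, $\mathrm{Ent}_{\mu'}(g^2)\le[2+\log(1/\min\mu')]\,\mathrm{Var}_{\mu'}g$; see the appendix of Ref.~\cite{dsc}. The chain rule and the tensorization of entropy now give
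\[
\KL(\nu_s|\mu)\le Y_U+\ee^{C\ell^{d-1}}\mathcal E(\sqrt{\phi_s})\le Y_U+\ee^{C\ell^{d-1}}Y/t,
\]
for every $\nu_0$. Choose $\ell=\min\{L,\lceil c(\log t)^{1/(d-1)}\rceil\}$ with $c$ small, and average over the couplings. \qed

\section*{Supplementary Note 2: Sparse sets and vacant bonds}

We begin the proof of Proposition~\ref{prop:static}. By symmetry we may assume $\kappa=\beta_2/\beta_1>1$, so that $c\ee^{-\Theta}\le\kappa-1\le C$. Distances are in the maximum norm, and $C_0$ is taken large.

\head{Reduction.} We shall find an even integer $D\le\ee^{C\Theta m^2}$ with the following property. Let $\Lambda'$ be a cube, and let $\cA\subset\Lambda'$ be a subset of a translate of $D\mathbb Z^d$ at distance at least $D$ from the boundary. Then for every $\lambda'\ge0$,
\begin{equation}\label{eq:sparse}
\E\,G_{\Lambda'}(\lambda',\cA)\le|\cA|\bigl(\tfrac12\lambda'^2+2\lambda'\ee^{-m^3}\bigr)+C|\Lambda'|\ee^{-cm^3}.
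\end{equation}
This suffices. Indeed, tile $\Lambda'$ with copies of $\Lambda$, and let $B'$ be the union of the copies of $B$. Cutting the bonds between copies gives $\ell^{-d}\E G_\Lambda(\lambda,B)\le|\Lambda'|^{-1}\E G_{\Lambda'}(\lambda,B')+C/\ell$. Removing from $B'$ the sites within distance $D$ of the boundary costs $o(|\Lambda'|)$ as $\Lambda'$ grows. By H\"older's inequality, $G_{\Lambda'}(\lambda,B')$ is at most the average of $G_{\Lambda'}(\lambda D^d,\cA)$ over the $D^d$ residue classes $\cA$ of $B'$. Eq.~\eqref{eq:sparse} then gives Proposition~\ref{prop:static}. From now on $G=G_{\Lambda'}(\lambda',\cA)$.

\head{Rails.} Since $D$ is even, the parity of $x_2+\dots+x_d$ is constant on $\cA$. The lines parallel to $e_1$ with the opposite parity are called \emph{rails}. They avoid $\cA$, and no two are adjacent. A rail site $u$ has a backward bond $(u-e_1,u)$, a forward bond $(u,u+e_1)$, and lateral bonds $(u,u+a)$ with $a\in\{\pm e_2,\dots,\pm e_d\}$. It is \emph{isolated} if these $2d$ couplings vanish. We also attach to $u$ the \emph{side bonds} $(u-e_1+a,u+a)$, which lie off the rails. Away from the boundary, every bond is of one of these kinds. A rail site is even or odd according to its first coordinate.

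\head{Interpolation.} We change the law of the disorder one piece at a time, as in Lindeberg's method~\cite{lindeberg}. The next lemma lets us add atoms at a very small cost.

\begin{lemma}\label{lem:interp}
Let $Q\subset\mathbb R^k$, $k\le2$, be a rectangle. Let $z$ have coordinates of modulus at most $A\ge1$ when $Q$ is rescaled to $[-1,1]^k$. Put $b=(n+1)^{2k}(2A)^{kn}$, or $b=(n+1)^{2k}$ if $z\in Q$. There is a signed measure $\gamma$ on $Q$, of total mass one and with density bounded by $b/|Q|$, with the following property. If $\Phi$ is analytic with bounded oscillation in a polydisc of radius $\varrho$, and $Q$ and $z$ lie in the concentric polydisc of radius $\varrho'\le\varrho/2$, then
\[
\Bigl|\Phi(z)-\int\Phi\,d\gamma\Bigr|\le Cb\,(\varrho'/\varrho)^n\operatorname{osc}\Phi .
\]
\end{lemma}

\begin{proof}
In rescaled coordinates, take the density $\prod_{i\le k}\sum_{l\le n}(2l+1)P_l(z_i)P_l(x_i)$ with respect to the uniform probability on $Q$, where $P_l$ are the Legendre polynomials. It reproduces the value at $z$ of every polynomial of degree at most $n$ in each variable. The bound on the density follows from $|P_l(x)|\le1$ for $|x|\le1$ and $|P_l(x)|\le(2|x|)^l$ for real $|x|>1$. Now approximate $\Phi$ by its Taylor polynomial and use Cauchy's estimates.
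\end{proof}

Analyticity comes from a simple remark. If a complex observable satisfies $|O|\le1/2$, then any average of $\ee^O$ lies within $\sqrt{\ee}-1<1$ of $1$, so its logarithm is analytic and bounded. Now $G$ is the difference of two log partition functions, with and without the $\lambda'$ term. Hence $G$ is analytic in any one coupling, with oscillation at most $C$, in a disc of fixed radius $\varrho=1/(4\beta_2)$ about any real value. This is uniform in $\lambda'$ and in the other couplings.

\head{Vacant bonds.} Apply Lemma~\ref{lem:interp} with $Q=[-\varrho/2,\varrho/2]$, $z=0$ and $n=m^3$; the resulting $\gamma$ is even. Choose $p=cm^{-6}$ so that the density of $p|\gamma|$ is at most $\rho/4$. Then
\[
P'=P+p(\delta_0-\gamma)
\]
is a symmetric probability law with an atom $p$ at zero. Replacing $P$ by $P'$ bond by bond changes $\E G$ by at most $C|\Lambda'|2^{-m^3}$.

Put $K=(\log m)^2$. We sample $P'$ by first giving each bond an independent \emph{type}.
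\begin{itemize}
\item \emph{Hard} bonds account for the density $\rho(x)[\ee^{-K}\mathbf 1_{|x|\le K}+\mathbf 1_{|x|>K}]$, of total mass $p_{\rm h}\le C\ee^{-cK}$.
\item Each of the $2d$ bonds of an even rail site is \emph{pinned} to zero with probability $p/2$.
\item The remaining bonds are \emph{soft}. Their law is symmetric and supported on $[-K,K]$. It has an atom at least $p/2$ at zero, atoms at least $(1-\bar\rho)/2$ at $\pm1$, no other atoms, and a density between $\rho/2$ and $4\rho$. The atoms at $\pm1$ are absent if $\bar\rho=1$.
\end{itemize}
Side bonds, and lateral bonds of odd sites, are never pinned.

\section*{Supplementary Note 3: Temperature-dependent links}

Summing out a spin whose only nonzero couplings have moduli $x,y$ leaves a dimensionless coupling of modulus
\[
k_\beta(x,y)=\tfrac12\log\frac{\cosh\beta(x+y)}{\cosh\beta(x-y)}
\]
between its two neighbors. Its sign is the product of the two signs. Let $\mathbf k=(k_{\beta_1},k_{\beta_2})$. The following lemma is where $T_1\ne T_2$ is used.

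\begin{lemma}\label{lem:range}
There are a constant $c_1\in(0,1]$ and $M\le Cm$ such that $\mathbf k\bigl((0,M]^2\bigr)$ contains
\[
\mathcal R=\bigl\{(k,\kappa k+\Delta):0<k\le m+1,\ \ee^{-2m}\le\Delta\le c_1(\kappa-1)\min(k,1)\bigr\}.
\]
\end{lemma}

\begin{proof}
Follow $\Delta=k_{\beta_2}-\kappa k_{\beta_1}$ along the level curve $\tanh\beta_1x\,\tanh\beta_1y=\tanh k$, from $x=y$ to $y=M$.

At $x=y$, put $s=2\beta_1x$. Then $k=\frac12\log\cosh s$ and $2\Delta=\log\cosh\kappa s-\kappa\log\cosh s$. The function $\varphi(s)=s\tanh s-\log\cosh s$ is increasing, and $\partial_\kappa(\kappa^{-1}\log\cosh\kappa s)=\varphi(\kappa s)/\kappa^2$. Integrating from $1$ gives $2\Delta\ge(\kappa-1)\varphi(s)$. Since $\varphi(s)/k\to2$ as $s\to0$, we get $\Delta\ge c_1(\kappa-1)\min(k,1)$.

At $y=M$, use $\beta x-\frac12\ee^{-2\beta(M-x)}\le k_\beta(x,M)\le\beta x$. For $M=Cm$ with $C$ large, the curve meets $y=M$ at some $x\le M/2$, and there $\Delta\le\frac\kappa2\ee^{-\beta_1M}\le\ee^{-2m}$. Continuity concludes the proof.
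\end{proof}

\head{The staircase.} Let $n_0=\lceil m\ee^m\rceil$ and $s_0=m/n_0$. Define pairs of couplings by
\[
z_{2j}=(js_0,\kappa js_0)\ \ (0\le j\le n_0),\qquad
z_{2j+1}=((j+1)s_0,\kappa js_0)\ \ (0\le j<n_0),\qquad
z_{2n_0+1}=(\infty,\kappa m).
\]
Consecutive pairs share a coordinate, and $z_0=(0,0)$. We call $j$ the \emph{level} of $z_j$, and $2n_0+1$ the top level.

\head{The auxiliary model.} Give each rail site $w$ at distance at least $3$ from the boundary two further independent variables. The first is a \emph{label} $\Lb_w$. It takes each value $(a,s,j)$, made of a lateral direction, a sign and a level, with probability $\alpha$, and is otherwise empty. The second is a pair of positive numbers with law $\pi$. Other sites count as having empty labels.

Call $w$ \emph{eligible} if $\Lb_{w+e_1}$ is empty and no forward or lateral bond of $w+e_1$ is hard. Two rules act at eligible sites.
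\begin{itemize}
\item \emph{Link.} Suppose $w$ is isolated and $\Lb_w=(a,s,j)$, with $z_j=(k_1,k_2)$. The Boltzmann weight of system $i$ is multiplied by $\exp[k_i(s\sigma_{w+e_1}\sigma_{w+a}-1)]$. For $k_i=\infty$ this factor is the constraint $\sigma_{w+e_1}=s\sigma_{w+a}$.
\item \emph{Compensation.} Suppose the forward bond and one lateral bond of $w$ are hard, and its other bonds vanish. The moduli of these two bonds are replaced by the pair attached to $w$, and their signs are kept.
\end{itemize}
Each link joins a rail site to a site off the rails, and no rail site is an endpoint of two links. The constraints can therefore always be satisfied.

\begin{lemma}\label{lem:aux}
One can choose $\pi$ and $\alpha\ge\ee^{-C\Theta m^2}$, with empty labels having probability at least $1/2$, so that the rules change $\E G$ by at most $C|\Lambda'|\ee^{-m^3/2}$.
\end{lemma}

\begin{proof}
Switch on the rules one site at a time, in decreasing order of the first coordinate. At site $w$, condition on everything except its $2d$ bonds, its label and its pair. This determines whether $w$ is eligible; assume that it is, and put $u=w+e_1$. The rules at $u$ then do nothing, and those at $w-e_1$ are not yet on. So the other rules do not depend on the variables left random, and they attach no link to $w$ or $u$.

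In both situations where a rule acts, we can sum out the spins at $w$, since $w\notin\cA$. The resulting constants cancel in $G$. So $G=G_{a,s}(k_1,k_2)$ is a function of the effective couplings, of sign $s$, between $u$ and $w+a$. Let $\pi_0$ be the law of the moduli of two hard bonds. The conditional mean of $G$ changes by
\begin{equation}\label{eq:change}
\sum_{a,s}\Bigl\{\alpha p^{2d}\sum_j\bigl[G_{a,s}(z_j)-G_{a,s}(z_0)\bigr]-\tfrac12p^{2d-2}p_{\rm h}^2\int G_{a,s}\circ\mathbf k\;d(\pi_0-\pi)\Bigr\}.
\end{equation}

We claim that there are signed measures $\gamma_j$ on $\mathcal R$, not depending on the conditioning, with mass one and density at most $\ee^{C\Theta m^2}$, such that
\begin{equation}\label{eq:atoms}
\Bigl|G_{a,s}(z_j)-\int G_{a,s}\,d\gamma_j\Bigr|\le\ee^{-m^3/2}.
\end{equation}
Let $Q(k,v)$ be the square with lower left corner $(k,\kappa k+c_1(\kappa-1)v/2)$ and side $c_1(\kappa-1)v/4\kappa$. It lies in $\mathcal R$ whenever $v\in\{\ee^{-m},1\}$ and $v\le k\le m+1/2$. We use Lemma~\ref{lem:interp} with $n=m^2$ and $A=C/(\kappa-1)$, so that $b\le\ee^{C\Theta m^2}$.

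For finite $z_j$ with first coordinate $k$, take $Q(k+\ee^{-m},\ee^{-m})$. By the remark in Note 2, $G_{a,s}$ is analytic with bounded oscillation in the polydisc of radius $1/4$ about $z_j$. Here $\varrho'\le C\ee^{-m}$, and the error is at most $\exp(C\Theta m^2-m^3)$.

For the top level, use the coordinates $E_i=\ee^{-2k_i}$ and the image of $Q(m,1)$. This is a rectangle, and the target $(0,\ee^{-2\kappa m})$ lies within $C/(\kappa-1)$ side lengths of it in each coordinate. Both partition functions are proportional to expressions $1+b_1E_1+b_2E_2+b_3E_1E_2$ with $0\le b_l\le\ee^{CK}$. To see the bound, flip $\sigma_u$, $\tau_u$ or both, and recall that $u\notin\cA$ and that the other bonds of $u$ are bounded by $K$. So we may take $\varrho=\ee^{-CK}/6$ and $\varrho'=\ee^{-2m}$, about the origin. Returning to the coordinates $k_i$ preserves the bound on the density. In both cases Eq.~\eqref{eq:atoms} follows from $m\ge C_0\Theta$.

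The map $\mathbf k$ is Lipschitz, and $\pi_0$ has density at least $p_{\rm h}^{-2}\ee^{-Cm^2}$ on $(0,M]^2$. By Lemma~\ref{lem:range}, the image $\mathbf k_*\pi_0$ dominates $p_{\rm h}^{-2}\ee^{-Cm^2}$ times Lebesgue measure on $\mathcal R$. There are at most $\ee^{Cm}$ levels. So for $\alpha=\ee^{-C\Theta m^2}$ with $C$ large,
\[
2\alpha p^2p_{\rm h}^{-2}\sum_j(\gamma_j-\gamma_0)=\psi\cdot\mathbf k_*\pi_0\qquad\text{with }|\psi|\le1 .
\]
The left side has total mass zero, so $\pi=(1-\psi\circ\mathbf k)\pi_0$ is a probability law. With this choice, Eq.~\eqref{eq:atoms} bounds Eq.~\eqref{eq:change} by $2\ee^{-m^3/2}$.
\end{proof}

\section*{Supplementary Note 4: Erasing a coupling}

Fix $A\subset\cA$, and let $f_i$ be the Gibbs average of $\prod_{x\in A}\sigma_x$ in auxiliary system $i$. Condition on the types of the bonds. The remaining variables $\omega$ (couplings, labels and pairs) have a product law $\mathsf P$, and we work in $L^2(\mathsf P)$.

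For a rail site $u$, let the window $W_u$ consist of the variables within distance $3$ of $u$. Let $V_{i,u}$ be the closed span of the functions of $\omega_{W_u}$ obtained from $f_i$ by fixing all other variables. Let $\Pi_{i,u}$ be the orthogonal projection onto $V_{i,u}^\perp$, acting on the variables in $W_u$ only. By construction, $\Pi_{i,u}f_i=0$.

\head{Moves.} Where there are no hard bonds nearby, no compensation acts, and $w$ is eligible exactly when $\Lb_{w+e_1}$ is empty. The following moves are then exact, whatever the values of the other variables.
\begin{enumerate}
\item[(M1)] Changing the level of a label by one preserves $f_i$, where $i$ is the coordinate shared by the two levels.
\item[(M2)] Changing $\Lb_w$ between empty and level $0$ preserves $f_1$ and $f_2$, provided $\Lb_{w-e_1}$ is empty or at level $0$. Indeed, the only links affected have zero strength.
\item[(M3)] Let $w=u-e_1$ be isolated, $\Lb_u$ empty, and $\Lb_w=(a,s,\mathrm{top})$. Let $x=J_{u,u+a}$ and $y=J_{w+a,u+a}$. Changing $(x,y)$ at fixed $y+sx$ preserves $f_1$, because $\sigma_u=s\sigma_{w+a}$ in system 1.
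\item[(M4)] If the labels at $u-e_1$, $u$ and $u+e_1$ are empty and all bonds of $u$ but one vanish, changing that bond preserves $f_1$ and $f_2$. Indeed, $u\notin A$, and summing over $\sigma_u$ gives a constant.
\end{enumerate}

A \emph{route of cost} $\Gamma$ is a sequence of maps $\phi_0=\mathrm{id},\phi_1,\dots,\phi_n$ of the space of $\omega$, with $n\le\Gamma$, such that:
\begin{itemize}
\item the image of $\mathsf P$ under each $\phi_l$ is at most $\Gamma\mathsf P$;
\item for each $l$ there is a pair $(i,u)$, not depending on $\omega$, such that $\phi_{l-1}(\omega)$ and $\phi_l(\omega)$ coincide or differ by a move that preserves $f_i$ and involves only $W_u$.
\end{itemize}
For any $g$, the function $(1-\Pi_{i,u})g$ is an $L^2$ limit of sums of products of a fixed section of $f_i$ and a function of the variables outside $W_u$. It therefore takes the same value at $\phi_{l-1}(\omega)$ and $\phi_l(\omega)$ almost surely. Thus $\|g\circ\phi_l-g\circ\phi_{l-1}\|\le2\sqrt\Gamma\,\|\Pi_{i,u}g\|$, and
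\begin{equation}\label{eq:route}
\|g-g\circ\phi_n\|^2\le4\Gamma^3\sum_{(i,u)\text{ used}}\|\Pi_{i,u}g\|^2 .
\end{equation}

\head{Isolating the next site.} Suppose $w=u-e_1$ is isolated. Levels are always changed one at a time, through $\min(j,l)$ with $l$ running over all levels, so the system preserved at each step does not depend on $\omega$. Put $\operatorname{sgn}0=1$, and proceed as follows.
\begin{enumerate}
\item Lower the nonempty labels at $u-2e_1,\dots,u+e_1$ to level $0$, and empty the last three.
\item For each $a$ in turn, with $(x,y)$ as in (M3), give $w$ the label $(a,s,0)$ with $s=-\operatorname{sgn}x\operatorname{sgn}y$, and raise it to the top. Replace $(x,y)$ by $(0,y')$, where $y'=\operatorname{sgn}y\,(|y|-|x|)$. Lower the label and empty it.
\item Set the forward bond of $u$ to zero by (M4).
\item If $u$ is odd, then for each $a$ use the label $(a,+)$ in the same way to replace $(0,y')$ by $(y',0)$, and set the lateral bond to zero again by (M4).
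\item Restore the four labels by reversing step 1.
\end{enumerate}
Call the resulting map $Z_u$. It isolates $u$, and alters only the forward, lateral and side bonds of $u$. Its value does not depend on the signs of the forward and lateral bonds, nor, if $u$ is odd, on those of the side bonds.

We check the cost. The variable $y'$ lies in $[-K,K]$. Its law has atoms only where the soft law does, and otherwise has density at most $C$. It is thus at most $\ee^{CK^2}$ times the soft law. Setting a soft bond to zero costs a factor at most $2/p\le\ee^{CK^2}$. Hence the image of $\mathsf P$ under $Z_u$ is at most $\ee^{CK^2}\mathsf P$. At intermediate stages four labels may also be altered, which costs a further factor $\alpha^{-4}$. There are at most $\ee^{Cm}$ moves.

\head{Isolating a distant site.} Block $k$ of a rail consists of its sites with first coordinates $2k-1$ and $2k$. Let $Z^k$ apply $Z_u$ to these two sites in order. Different blocks of a rail alter different variables, so these maps commute. If site $2k-2$ is isolated, the moves above realize $Z^k$, which isolates site $2k$.

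We now use the recursion of reversible computation and of the East model~\cite{bennett,cdg}. \emph{If site $2k$ is isolated and $1\le l\le2^j$, then $Z^{k+l}$ alone can be realized by doing or undoing at most $3^j$ block maps, with at most $j+1$ blocks altered at a time.} This is clear for $l=1$. Otherwise write $l=l_1+l_2$ with $1\le l_1,l_2\le2^{j-1}$. Realize $Z^{k+l_1}$, realize $Z^{k+l}$ from there, and run the first sequence backwards.

A \emph{seed} is an even rail site whose $2d$ bonds are all pinned, so that it is always isolated. Put $R=m^{12d+2}$. Suppose block $k$ has a seed at most $R$ blocks behind it, with no hard bond within distance $5$ of that stretch of rail. Then $Z^k$ is the end of a route of cost
\begin{equation}\label{eq:cost}
\ee^{Cm}R^{C}\alpha^{-4}\ee^{CK^2\log R}\le\ee^{C\Theta m^2}.
\end{equation}
Likewise, away from hard bonds, the map that empties $\Lb_w$ is the end of a route of this cost. One lowers $\Lb_{w-e_1}$ and $\Lb_w$, empties $\Lb_w$, and raises $\Lb_{w-e_1}$ again.

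\head{Movable variables.} Tile space with boxes of side $R$. A box is \emph{good} if the concentric box of side $9R$ lies in $\Lambda'$, contains no hard bond, and has a seed among any $R$ consecutive sites of each rail. Even sites are seeds independently with probability $(p/2)^{2d}\ge cm^{-12d}$. Away from the boundary, a box thus fails to be good with probability
\begin{equation}\label{eq:bad}
p_{\rm bad}\le CR^d\bigl(\ee^{-cK}+\ee^{-cm^2}\bigr),
\end{equation}
which tends to zero as $m\to\infty$. A label or bond within distance $3$ of a good box is called \emph{movable}, unless it is a side bond of an even site. These exceptional bonds are pairwise disjoint.

For a bond or label $v$, let $\mathsf F_v$ reverse its sign, and define $n_vg=(g-g\circ\mathsf F_v)/2$. The $n_v$ are commuting orthogonal projections. For movable $v$ we have built a route, inside the box of side $9R$, whose end $Z$ satisfies $Z\circ\mathsf F_v=Z$. Since $\mathsf F_v$ preserves $\mathsf P$, it follows that $\|n_vg\|\le\|g-g\circ Z\|$. Sum Eq.~\eqref{eq:route} over $v$, using Eq.~\eqref{eq:cost}. Each pair $(i,u)$ is used at most $CR^d$ times, so as quadratic forms
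\begin{equation}\label{eq:form}
\sum_{i,u}\Pi_{i,u}\ \ge\ \Gamma^{-1}\sum_{v\text{ movable}}n_v,\qquad \Gamma=\ee^{C\Theta m^2}.
\end{equation}

\section*{Supplementary Note 5: Decay of the two-temperature correlations}

\head{Gauge symmetry.} Regard a nonempty label $\Lb_w=(a,s,j)$ as an edge of sign $s$ between $w+e_1$ and $w+a$. A gauge transformation $\epsilon\in\{\pm1\}^{\Lambda'}$ multiplies the sign of every bond and label by $\epsilon_x\epsilon_y$, where $x,y$ are its endpoints. It preserves $\mathsf P$. Both $f_i$ belong to the space $\mathcal H_A$ of functions that it multiplies by $\prod_{x\in A}\epsilon_x$. The transformation acts on each variable separately and preserves each $V_{i,u}$. Hence the $\Pi_{i,u}$ preserve $\mathcal H_A$.

Assume $D\ge100R$, and put $l=\lfloor D/4R\rfloor$. For $x\in A$, consider chains of $l$ distinct boxes that start at the box of $x$, with consecutive boxes touching. Let $\mathfrak n_x$ be the least number of good boxes in such a chain. We claim that
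\begin{equation}\label{eq:number}
\sum_{v\text{ movable}}n_v\ge c\sum_{x\in A}\mathfrak n_x\qquad\text{on }\mathcal H_A .
\end{equation}
We follow the argument of Refs.~\cite{chatterjee,cks}. Given everything but the signs, the signs of the nonzero bonds and nonempty labels are independent and uniform. Expand $g\in\mathcal H_A$ in products of these signs over sets $S$ of edges. On each product, $n_v$ acts as $\mathbf 1_{v\in S}$. By gauge symmetry, only sets whose odd-degree vertices are exactly $A$ occur.

Such a set contains, for each $x\in A$, a self-avoiding path from $x$ to another point of $A$, at distance at least $D$. Erase loops from the sequence of boxes visited, and keep the first $l$. Near each good box among these the path has two consecutive edges, and at least one of them is movable. Each edge is counted for at most $C$ boxes, and the chains of different $x$ are disjoint. This proves Eq.~\eqref{eq:number}.

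\head{From a quadratic form to an overlap.} The next statement is a variant of the detectability lemma of Aharonov, Arad, Landau and Vazirani~\cite{aalv}.

\begin{lemma}\label{lem:detect}
If $\sum_{i,u}\Pi_{i,u}\ge\Xi\ge0$ on $\mathcal H_A$, then $|\int f_1f_2\,d\mathsf P|\le\ee^{-c\Xi}$, where $c$ depends only on $d$.
\end{lemma}

\begin{proof}
Sort the projections into classes according to $i$ and to $u$ modulo $8$, with the classes of system 1 first. Projections in a class have disjoint windows and commute. Let $S_1,\dots,S_n$ be the class sums, where $n\le2\cdot8^d$, and put
\[
\mathsf X(s)=\ee^{-sS_1}\cdots\ee^{-sS_n}.
\]
Since $\Pi_{i,u}f_i=0$, we have $(f_1,\mathsf X(s)f_2)=(f_1,f_2)$. Also $\mathsf X'=-\mathsf B\mathsf X$, where $\mathsf B=\sum_kU_kS_kU_k^{-1}$ and $U_k=\ee^{-sS_1}\cdots\ee^{-sS_{k-1}}$.

Let $\Pi$ be in class $k$. In $U_k\Pi U_k^{-1}$ all factors cancel, except a bounded number of the form $1+(\ee^{\mp s}-1)\Pi'$ with $\Pi'$ at bounded distance from $\Pi$. For $0\le s\le1$, the difference $U_k\Pi U_k^{-1}-\Pi$ is therefore a sum of boundedly many products of nearby projections, with coefficients $O(s)$. If such a product starts with $\Pi'$ and ends with $\Pi''$, its quadratic form at $g$ is at most $\|\Pi'g\|\,\|\Pi''g\|\le\frac12(g,(\Pi'+\Pi'')g)$ in modulus. Summing,
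\[
(g,\mathsf Bg)\ge(1-Cs)\sum_{i,u}(g,\Pi_{i,u}g).
\]
Since $\mathsf X(s)f_2\in\mathcal H_A$, we get $\frac{d}{ds}\|\mathsf Xf_2\|^2\le-2(1-Cs)\,\Xi\,\|\mathsf Xf_2\|^2$ for $s\le1/C$. Integrate up to $s=1/C$, and use $\|f_i\|\le1$.
\end{proof}

\head{Average over the types.} Eqs.~\eqref{eq:form} and~\eqref{eq:number} and Lemma~\ref{lem:detect} give
\[
\Bigl|\int f_1f_2\,d\mathsf P\Bigr|\le\prod_{x\in A}\ee^{-c\,\mathfrak n_x/\Gamma}.
\]
The $\mathfrak n_x$ depend on the types in disjoint regions, so they are independent. There are at most $3^{dl}$ chains from a given box, and at most $2^l$ ways to choose which of their boxes are not good. Among any $l/2$ boxes, at least $l/(2\cdot10^d)$ have independent status. By Eq.~\eqref{eq:bad}, for $m$ large,
\[
\Pp(\mathfrak n_x<l/2)\le3^{dl}\,2^l\,p_{\rm bad}^{\,l/(2\cdot10^d)}\le\ee^{-l}.
\]
Choose an even $D$ of order $CRm^3\Gamma\le\ee^{C\Theta m^2}$, so that $\E\,\ee^{-c\,\mathfrak n_x/\Gamma}\le2\ee^{-m^3}$. Writing $f_{i,A}$ to display the dependence on $A$, we conclude that
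\[
|\E[f_{1,A}f_{2,A}]|\le\bigl(2\ee^{-m^3}\bigr)^{|A|}\qquad\text{for every }A\subset\cA .
\]
Finally, expand $\ee^{\lambda'\sigma_x\tau_x}=\cosh\lambda'+\sigma_x\tau_x\sinh\lambda'$. In the auxiliary model, Jensen's inequality gives
\[
\E G\le\log\E\,\ee^G\le|\cA|\log\bigl(\cosh\lambda'+2\ee^{-m^3}\sinh\lambda'\bigr)\le|\cA|\bigl(\tfrac12\lambda'^2+2\lambda'\ee^{-m^3}\bigr).
\]
Adding the replacement errors from Note 2 and Lemma~\ref{lem:aux} yields Eq.~\eqref{eq:sparse}, and hence Proposition~\ref{prop:static}. \qed

\end{document}
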